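\documentclass[11pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\title{Orthodiagonal Maps, t-Embeddings, and the Convergence of Discrete Gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Discrete harmonic functions on fine orthodiagonal maps converge to harmonic functions, however degenerate the faces are. It has remained open whether their gradients stay bounded. On general t-embeddings, Chelkak, Laslier and Russkikh showed that the gradient is either bounded or exponentially large in the inverse mesh, and ruled out the second possibility by assuming a non-degeneracy condition, Exp-Fat.

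\medskip\noindent We prove that the gradient is always bounded. Discrete harmonic functions are Lipschitz at every scale on all orthodiagonal maps, and on all Tutte embeddings and t-embeddings that are elliptic at large scales. On orthodiagonal maps of mesh $\eps$, we deduce that the gradient on every edge is within $O(\eps\log(1/\eps))$ of the gradient of a continuous harmonic function, and that this order is optimal. As applications, we find the asymptotic size of each tile in the rectangle tilings studied by Binder and Pechersky, and the scaling limit of the edge correlations of the uniform spanning tree.
\end{abstract}

\tableofcontents

\section{Introduction}

Many local observables of planar lattice models are discrete derivatives. Edge correlations of the uniform spanning tree are mixed differences of a Green function \cite{BuPe}, and the dimer coupling function is the gradient of a harmonic function on an auxiliary graph \cite{KS,CLR}. To take scaling limits of such quantities, one needs a discrete version of Cauchy's estimate, which bounds the derivative of a harmonic function by its oscillation. On isoradial graphs with bounded angles this estimate was proved by Chelkak and Smirnov \cite{CS}, using Kenyon's asymptotics for the Green function \cite{Ke}.

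For the functions themselves, no regularity of the lattice is needed. Following Skopenkov \cite{Sk} and Werness \cite{We}, Gurel-Gurevich, Jerison and Nachmias \cite{GJN} proved convergence of the Dirichlet problem on arbitrary orthodiagonal maps. Polynomial rates were obtained in \cite{BG,Pe}. Binder and Pechersky \cite{BP} showed that the associated rectangle tilings of Brooks, Smith, Stone and Tutte \cite{BSST} converge to the conformal map. These are all statements about uniform convergence. They give no useful information about the difference quotient across an edge, which may be arbitrarily short compared with the mesh.

Two partial results on gradients are known. Pechersky \cite{Pe} proved a Lipschitz bound on orthodiagonal maps for pairs of points at mesoscopic distance. In the broader setting of t-embeddings \cite{KLRR,CLR}, Chelkak, Laslier and Russkikh proved a dichotomy \cite[Section 6]{CLR}: at mesh $\delta$, the gradient of a bounded harmonic function is either bounded or exceeds $e^{c/\delta}$ somewhere. They excluded the second alternative by the assumption Exp-Fat, which forbids long chains of exponentially thin faces. Versions of this assumption recur in later work on dimers and the Ising model \cite{CLR2,Ch,Ma}. Basok, Chelkak, Laslier and Russkikh \cite[Section 1.5]{BCLR} prove convergence of gradients on Tutte embeddings under it, and leave open whether gradients are bounded in general.

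In this paper we answer that question. Theorem \ref{thm:main} gives the Cauchy estimate on orthodiagonal maps, Tutte embeddings and t-embeddings, with no assumption on lengths, angles or degrees. Uniform convergence to a $C^1$ limit therefore always implies convergence of the gradient on every edge. On orthodiagonal maps we also find the optimal rate (Theorem \ref{thm:rate}). For rectangle tilings, the result is the analogue of the theorem of He and Schramm \cite{HS} that ratios of radii in circle packings converge to the modulus of the derivative of the Riemann map.

The proof of the Cauchy estimate is topological, and uses neither random walks nor energy estimates. Comparing a solution with linear functions through its level sets is an old idea in two dimensions. It underlies Rad\'o's gradient bound for saddle surfaces \cite{Ra} and the embedding theorems of Tutte and Floater \cite{Tu,Fl}, and \cite{HS} also rests on a topological comparison. Rad\'o's argument needs control of the boundary values at all scales, which is unavailable here. We instead follow level curves of the \emph{conjugate} function, whose exit points can be located from macroscopic information alone, and we rotate the linear function.

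All of our estimates are interior estimates. We do not treat the version of the dichotomy used for the Ising model in \cite{Ch,Ma}, in which a function is controlled by the primitive of its square.

\subsection{Organization}
\begin{itemize}
\item Section \ref{sec:prelim} recalls the three settings and ends with the main theorems.
\item Section \ref{sec:top} proves a Cauchy estimate for families of sense-preserving maps. We first describe the argument for ordinary holomorphic functions.
\item Section \ref{sec:lip} shows that each setting supplies such a family, which proves Theorem \ref{thm:main}.
\item Section \ref{sec:rate} derives the rate of convergence of gradients.
\item Section \ref{sec:app} treats tilings and spanning trees. The appendix contains the Green function estimates used there and the example showing that our rate is optimal.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

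We write $B(z,r)$ for an open disk and $\osc$ for the supremum minus the infimum.

\subsection{Orthodiagonal Maps}

An \textbf{orthodiagonal map} $G$ is a finite bipartite plane graph with straight edges whose interior faces are quadrilaterals with perpendicular diagonals. The faces need not be convex. The two vertex classes $V^\bullet$ and $V^\circ$ are called primal and dual. The \textbf{mesh} is the largest edge length, and $\widehat G$ is the interior of the union of the closed interior faces. For a face $Q$ with vertices $v_1,w_1,v_2,w_2$ in counterclockwise order and $v_j\in V^\bullet$, set
\[
e^\bullet_Q=v_2-v_1,\qquad e^\circ_Q=w_2-w_1,\qquad c_Q=\frac{|e_Q^\circ|}{|e_Q^\bullet|},\qquad \tau_Q=\frac{e^\bullet_Q}{|e^\bullet_Q|}.
\]
Then $e_Q^\circ=ic_Qe_Q^\bullet$ and $2\Area(Q)=|e_Q^\bullet||e_Q^\circ|$. The primal diagonals, with conductances $c_Q$, form a network with Laplacian $\Delta^\bullet h(v)=\sum_{v'\sim v}c_{vv'}(h(v')-h(v))$. The \textbf{gradient} of $h:V^\bullet\to\R$ on $Q$ is $\nabla_Qh=(h(v_2)-h(v_1))/|e_Q^\bullet|$.

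If $h$ is \textbf{harmonic} in a simply connected region, meaning that $\Delta^\bullet h=0$ there, then it has a \textbf{conjugate} $h^*$ on the dual vertices, defined by
\begin{equation}\label{eq:CR}
h^*(w_2)-h^*(w_1)=c_Q\big(h(v_2)-h(v_1)\big).
\end{equation}
For $a\in\C$, the function $\Re(az)$ is harmonic, with conjugate $\Im(az)$.

\subsection{Tutte Embeddings}

A \textbf{Tutte embedding} is a straight-line drawing of a planar network with convex faces in which the position is harmonic at each inner vertex. Conjugates are defined on faces by \eqref{eq:CR}, where $w_1$ and $w_2$ are the faces to the right and left of the edge $v_1v_2$. The \textbf{dual embedding} $\Psi$ is defined by $\Psi(w_2)-\Psi(w_1)=ic_{v_1v_2}(v_2-v_1)$, so that $\Re(az)$ has conjugate $\Im(a\Psi)$. We regard $\Psi$ as a function on the plane that is constant on each face. As in \cite{BCLR}, the embedding satisfies $\mathrm{LIP}(\Lambda,\delta)$ on a disk that it covers if, for $z,z'$ in the disk with $|z-z'|\ge\delta$,
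\begin{equation}\label{eq:LIP}
|\Psi(z)-\Psi(z')|\le\Lambda|z-z'|,\qquad
\Re\Big[\overline{(z-z')}\,\big(\Psi(z)-\Psi(z')\big)\Big]\ge\Lambda^{-1}|z-z'|^2 .
\end{equation}
It is shown in \cite{BCLR} that this is equivalent to ellipticity of the random walk above scale $\delta$. It forces faces to have diameter at most $\delta$, but allows them to be arbitrarily degenerate.

\subsection{t-Embeddings}

We follow \cite{CLR}. A \textbf{t-embedding} is a tiling by convex polygons, properly colored black and white, in which the black angles at each vertex sum to $\pi$. One can attach to each face a unit complex number $\eta$, defined up to sign, so that the edge between a black face $b$ and a white face $w$ is parallel to $\bar\eta_b\bar\eta_w$. The \textbf{origami map} $O$ is the continuous map with $dO=\eta_w^2\,dz$ on white faces and $dO=\bar\eta_b^2\,d\bar z$ on black faces. It is an isometry on each face. The condition $\mathrm{Lip}(\kappa,\delta)$, where $\kappa<1$, says that $|O(z)-O(z')|\le\kappa|z-z'|$ whenever $|z-z'|\ge\delta$.

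A function $F$ on black faces is \textbf{t-holomorphic} if $F(b)\in\eta_b\R$ and $\oint_{\partial w}F\,dz=0$ for each white face $w$. Its \textbf{primitive} $I$ is defined on the closed black faces by $dI=F(b)\,dz$. We extend $I$ to each white face by cutting that face into triangles along diagonals, in any way, and interpolating affinely. Then $I(w)$ lies in a line parallel to $\bar\eta_w$. The real parts of primitives are the harmonic functions on the \textbf{T-graph}, the image of the tiling under $z+O(z)$, and $F$ is their discrete gradient \cite[Section 4]{CLR}. The ``constant'' t-holomorphic functions $a+\bar a\eta_b^2$ have primitives
\begin{equation}\label{eq:const}
az+\bar a\,\overline{O}=\Re\big(a(z+O)\big)+i\Im\big(a(z-O)\big).
\end{equation}

\subsection{Statement of the Main Results}

\begin{thm}\label{thm:main}
Let $B=B(z_0,R)$ and $B'=B(z_0,R/2)$.
\begin{enumerate}
\item[(i)] There is an absolute constant $C$ with the following property. Let $G$ be an orthodiagonal map of mesh at most $\eps$, with $B\subset\widehat G$ and $R\ge C\eps$. Let $h$ be harmonic at the primal vertices of $B$, with oscillation at most $M$ on these vertices. Then
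\[
|h(x)-h(y)|\le CM\,\frac{|x-y|}{R}\qquad\text{for all primal vertices }x,y\in B'.
\]
\item[(ii)] The same holds, with $C=C(\Lambda)$, on any Tutte embedding that satisfies $\mathrm{LIP}(\Lambda,\delta)$ on $B$, provided $R\ge C\delta$.
\item[(iii)] There is $C=C(\kappa)$ with the following property. Suppose a t-embedding covers $B$ and satisfies $\mathrm{Lip}(\kappa,\delta)$ there, with $R\ge C\delta$. Let $F$ be t-holomorphic on $B$, with primitive $I$, and let $\osc_B\Re I\le M$. Then $I$ is Lipschitz on $B'$ with constant $CM/R$. In particular, $|F(b)|\le CM/R$ for every black face $b$ that meets $B'$.
\end{enumerate}
\end{thm}

Part (iii) says that the first alternative in the dichotomy of \cite{CLR} always holds. By covering, $B'$ may be replaced by any smaller concentric disk, at the cost of a larger constant.

\begin{thm}\label{thm:rate}
In the setting of Theorem \ref{thm:main}(i), there is a continuous harmonic function $f$ on $B'$ with $\osc f\le CM$ such that, for all primal vertices $x,y\in B'$,
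\[
|h(x)-f(x)|\le CM\frac{\eps}{R},\qquad
\big|(h-f)(x)-(h-f)(y)\big|\le CM\,\frac{\eps}{R}\log\Big(\frac R\eps\Big)\,\frac{|x-y|}{R}.
\]
The order $\eps\log(1/\eps)$ in the second estimate cannot be improved.
\end{thm}

\section{A Cauchy Estimate for Sense-Preserving Maps}\label{sec:top}

\subsection{The Argument in the Continuous Setting}

Let $f$ be holomorphic and bounded by $1$ in the unit disk, and let $p,q$ be close to the origin. Take $a\in\C$ of large modulus $\rho$. Follow the level curve of $\Im(f-az)$ from $p$ in the direction in which $\Re(f-az)$ increases. From $q$, follow the level curve in the direction in which it decreases. Since $f-az$ is close to $-az$, these two rays leave the disk near $-\bar a/\rho$ and $\bar a/\rho$.

Suppose that $\Re f(p)-\Re f(q)>\rho|p-q|$. Then $\Re(f-az)$ is larger at $p$ than at $q$ whenever $|a|=\rho$, so the two rays never meet. As $a$ makes a full turn, the end of the ray from $q$ goes once around $p$, while the ray stays disjoint from a path joining $p$ to the boundary. This is impossible, and so $\Re f(p)-\Re f(q)\le\rho|p-q|$. The only local property of $f$ used here is that the maps $f-az$ preserve orientation.

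\subsection{Level Curves}

Let $\mathbb D$ be the closed unit disk. In this section all maps are continuous and piecewise affine on a triangulated polygon containing $\mathbb D$. Call $J=g+ig^*$ \textbf{sense-preserving} if its Jacobian is nonnegative on every triangle. Call it \textbf{nondegenerate} if, from every point of $\mathbb D$, some path on which $J$ is constant leads to $\partial\mathbb D$ or to a triangle of positive Jacobian.

If $t$ is not the value of $g$ at a vertex, then $\{g=t\}$ is a finite union of disjoint polygonal arcs and loops. Orient them so that $\{g>t\}$ is on the right. If $J$ is sense-preserving, then $g^*$ is nondecreasing along them. Similarly, $g$ is nondecreasing along the level curves of $g^*$, oriented with larger values of $g^*$ on the left. In both cases the increase is strict in triangles of positive Jacobian.

\begin{lem}\label{lem:ray}
Let $J$ be sense-preserving and nondegenerate, let $D\subset\mathbb D$ be a closed disk with $p$ in its interior, and let $\eta>0$. There is a path in $D$ from $p$ to $\partial D$ on which
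\[
|g^*-g^*(p)|\le\eta\qquad\text{and}\qquad g\ge g(p)-\eta .
\]
There is also such a path with $g\le g(p)+\eta$ in place of the second condition.
\end{lem}

We call these paths the \textbf{ascending} and \textbf{descending rays} from $p$.

\begin{proof}
Move from $p$, keeping $J$ constant, to a triangle of positive Jacobian. Step inside it to a point where $g^*$ does not take a vertex value, changing $J$ by less than $\eta$. Then follow the level curve of $g^*$ forwards or backwards. This curve is not a loop, because $g$ is monotone along it and strictly so at the start. It therefore reaches the boundary of the polygon. Stop the whole path when it first meets $\partial D$.
\end{proof}

In the next statement, $W$ and $W^*$ play the roles of the primal and dual positions. For $I=u+iu^*$ and $a\in\C$, write
\[
g_a=u-\Re(aW),\qquad g_a^*=u^*-\Im(aW^*),\qquad J_a=g_a+ig_a^* .
\]

\begin{prop}\label{prop:key}
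Let $\Lambda\ge1$, $c=(100\Lambda^2)^{-1}$ and $\delta\le c$. Suppose that:
\begin{enumerate}
\item[(H1)] $|W(z)-z|\le\delta$ on $\mathbb D$;
\item[(H2)] $W^*$ satisfies the inequalities \eqref{eq:LIP} for all $z,z'\in\math\mathbb D$ with $|z-z'|\ge\delta$;
\item[(H3)] $J_a$ is sense-preserving for all $a$, and nondegenerate for all $a$ outside a finite union of lines.
\end{enumerate}
If $\osc_{\mathbb D}u\le M$, then, with constants depending only on $\Lambda$,
\begin{align}
\osc_{\frac12\mathbb D}u^*&\le C_1M,\label{eq:conj}\\
|u(p)-u(q)|&\le C_2M\,|W(p)-W(q)|\qquad\text{for }p,q\in B(0,c).\label{eq:lip}
\end{align}
\end{prop}

In the proof we may assume that $M>0$ and $0\le u\le M$. By (H2), passing through a third point when necessary, $W^*(\mathbb D)$ has diameter at most $4\Lambda$.

\subsection{The Real Part Controls the Imaginary Part}

\begin{proof}[Proof of \eqref{eq:conj}]
We construct a circuit along which $u^*$ is almost increasing, and hence almost constant. For $k\in\mathbb Z/4\mathbb Z$, let
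\[
S_k=i^k\big([0.55,0.65]\times[-0.7,0.7]\big)\subset\mathbb D,\qquad a_k=-100M\,i^{-k}.
\]
Refine the triangulation so that each $S_k$ is a union of triangles. By (H1), $g_{a_k}$ differs from $100M\Re(i^{-k}z)$ by at most $2M$. So it is at most $57M$ on the inner long side of $S_k$ and at least $63M$ on the outer one. Fix a generic level $t$ between these values.

Along the bottom side of $S_0$, read from left to right, $g_{a_0}$ crosses $t$ upwards once more than it does downwards. Thus one more oriented level arc enters $S_0$ through this side than leaves through it. No level arc meets the long sides, so some arc $\gamma_0$ crosses $S_0$ from bottom to top. In the same way we get an arc $\gamma_k$ crossing each $S_k$ lengthwise, in the counterclockwise direction about the origin. Since $g^*_{a_k}$ is nondecreasing on $\gamma_k$,
\begin{equation}\label{eq:drop}
u^*(z')\ge u^*(z)-400\Lambda M\qquad\text{whenever $z'$ comes after $z$ on $\gamma_k$.}
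\end{equation}

Let $\gamma_k^-$ be the part of $\gamma_k$ before its first visit to the segment that bisects the long sides of $S_k$, and let $\gamma_k^+$ be the part after its last visit. The arcs $\gamma_k^+$ and $\gamma_{k+1}^-$ cross the square $S_k\cap S_{k+1}$ in transverse directions, so they meet at a point $z_k$. On $\gamma_k$, the point $z_k$ comes after $z_{k-1}$. The four subarcs from $z_{k-1}$ to $z_k$ form a closed curve $\Gamma$ that winds once around $\frac12\mathbb D$. Any point of $\Gamma$ can be reached from any other by moving forwards along at most five subarcs. By \eqref{eq:drop}, $\osc_\Gamma u^*\le2000\Lambda M$.

Finally, let $p\in\frac12\mathbb D$, and choose $|a|\le M$ with $J_a$ nondegenerate. Lemma \ref{lem:ray} gives a path from $p$ to $\partial\mathbb D$ on which $|g_a^*-g_a^*(p)|\le M$. It meets $\Gamma$ at a point $z$, and $|u^*(p)-u^*(z)|\le M+4\Lambda M$.
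\end{proof}

\subsection{Rotating the Rays}

\begin{proof}[Proof of \eqref{eq:lip}]
Let $D=\frac12\mathbb D$ and $\rho=40\Lambda^2(C_1+1)M$. Suppose, for a contradiction, that $u(p)-u(q)>\rho|W(p)-W(q)|$. Then there is $\eta\in(0,M]$ such that
\begin{equation}\label{eq:gap}
g_a(p)-g_a(q)\ge5\eta\qquad\text{whenever }|a|=\rho .
\end{equation}
For all but finitely many $a$ on this circle, $J_a$ is nondegenerate. For such $a$, let $P_a$ be an ascending ray from $p$ and $Q_a$ a descending ray from $q$, as in Lemma \ref{lem:ray}. They meet $\partial D$ only at their endpoints, which we call $x_a$ and $y_a$.

\medskip\noindent\textbf{Step 1: Locating the endpoints.} Let $(s,z)$ be either $(p,x_a)$ or $(q,y_a)$, and set
\[
\zeta=a(z-s),\qquad\zeta^*=a\big(W^*(z)-W^*(s)\big).
\]
Then $|\zeta|\ge\rho/4$. Since $|g_a^*(z)-g_a^*(s)|\le\eta$, estimate \eqref{eq:conj} gives $|\Im\zeta^*|\le(C_1+1)M$. By (H2),
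\[
\Lambda^{-1}|\zeta|^2\le\Re(\bar\zeta\zeta^*)\le\Lambda|\zeta|\,|\Re\zeta|+|\zeta|\,|\Im\zeta^*| ,
\]
and therefore $|\Re\zeta|\ge\rho/(8\Lambda^2)$.

For the ascending ray, $g_a(z)\ge g_a(p)-\eta$ and (H1) give $\Re\zeta\le2M+2\rho\delta<\rho/(8\Lambda^2)$. So $\Re\zeta$ is negative. For the descending ray it is positive, for the same reason. Since $|s|<c$, we conclude that
\begin{equation}\label{eq:ends}
\Re(ax_a)\le-\frac{\rho}{16\Lambda^2},\qquad \Re(ay_a)\ge\frac{\rho}{16\Lambda^2}.
\end{equation}

\medskip\noindent\textbf{Step 2: Making a full turn.} Choose nondegenerate parameters $a_0,a_1,\dots,a_N=a_0$ going once counterclockwise around the circle $|a|=\rho$. Take the steps so small that
\[
|a_{k+1}-a_k|<\frac{\rho}{16\Lambda^2}\qquad\text{and}\qquad |g_{a_{k+1}}-g_{a_k}|\le\eta\quad\text{on }D .
\]
Write $P_k,Q_k,x_k,y_k$ for the corresponding rays and endpoints, with $Q_N=Q_0$. On $P_k$ we have $g_{a_k}\ge g_{a_k}(p)-\eta$. On $Q_k\cup Q_{k+1}$ we have $g_{a_k}\le g_{a_k}(q)+3\eta$. By \eqref{eq:gap}, $P_k$ is disjoint from $Q_k\cup Q_{k+1}$.

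By \eqref{eq:ends}, the half-circle $\{z\in\partial D:\Re(a_kz)>0\}$ contains $y_k$ and $y_{k+1}$ but not $x_k$. Let $\sigma_k$ be the arc from $y_k$ to $y_{k+1}$ in this half-circle. The loop $Q_k+\sigma_k-Q_{k+1}$ avoids $P_k$ and the radial half-line from $x_k$ to infinity. Hence it has winding number zero about $p$. Summing over $k$, the loop $\sigma_0+\dots+\sigma_{N-1}\subset\partial D$ has winding number zero about $p$, and so also about the origin.

On the other hand, let $\theta_k=\arg(a_ky_k)\in(-\pi/2,\pi/2)$. The increment of the argument along $\sigma_k$ is $\theta_{k+1}-\theta_k-\arg(a_{k+1}/a_k)$. These increments sum to $-2\pi$, a contradiction. Exchanging $p$ and $q$ completes the proof, with $C_2M=\rho$.
\end{proof}

\section{Discrete Harmonic Functions are Lipschitz}\label{sec:lip}

\subsection{Proof of Theorem \ref{thm:main} for Orthodiagonal Maps and Tutte Embeddings}

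\begin{proof}
In the Tutte case, choose a point inside each face and join it to the vertices of that face. In both cases we then have a tiling by quadrilaterals $v_1w_1v_2w_2$. To treat the cases together, set $\Psi(w)=w$ and $\delta=\eps$ for an orthodiagonal map.

We first turn a conjugate pair $(g,g^*)$ into a continuous version of its rectangle tiling map. Identify each quadrilateral with the square $\{|x|+|y|\le1\}$ by an orientation-preserving piecewise affine homeomorphism that is affine on each side and sends $v_1,w_1,v_2,w_2$ to $-1,-i,1,i$. The midpoints of the sides cut the square into a central square and four corner triangles.

At the midpoint of a side $vw$, put $J=g(v)+ig^*(w)$. At each primal or dual vertex, copy the value from the midpoint of one incident side, chosen once and for all. Extend $J$ affinely to the central squares and corner triangles. Then $\Re J$ depends linearly on $g$, $\Im J$ depends linearly on $g^*$, and $\Re J=g$ at primal vertices.

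On the central square, in the model coordinates, the Jacobian is
\[
\big(g(v_2)-g(v_1)\big)\big(g^*(w_2)-g^*(w_1)\big)=c_{v_1v_2}\big(g(v_2)-g(v_1)\big)^2\ge0 .
\]
On a corner triangle, one of $\Re J$ and $\Im J$ is constant. So $J$ is sense-preserving.

Suppose that $g$ has a nonzero increment on every edge. We claim that $J$ is nondegenerate. The corner triangles at a vertex form a disk bounded by sides of central squares, and on this disk $J$ takes values in a line. A connected component of a level set in the disk either reaches its boundary, or contains or surrounds the central vertex. In the latter cases it meets the chosen half-side, on which $J$ is constant, and so it again reaches the boundary. This proves the claim.

Let $I=u+iu^*$ be the map built from $h$ and its conjugate. Let $W$ and $W^*$ be the extensions, by the same two rules, of the position on primal vertices and of $\Psi$ on dual vertices. Then $J_a$ is the map built from the conjugate pair $(h-\Re(az),\,h^*-\Im(a\Psi))$. The increment of $h-\Re(az)$ on a given edge vanishes only for $a$ on a line, so (H3) holds.

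Each value $W(z)$ is a convex combination of vertices within $O(\delta)$ of $z$, which gives (H1). Likewise, $W^*(z)$ is within $O(\delta)$ of $z$ in the orthodiagonal case, and within $O(\Lambda\delta)$ of $\Psi(z)$ in the Tutte case. This gives (H2), after increasing $\delta$ and $\Lambda$ by constant factors.

Given a primal vertex $x\in B'$, apply Proposition \ref{prop:key} to the disk $\overline{B(x,R/4)}$, rescaled to $\mathbb D$. Since $u=h$ and $W(y)=y$ at primal vertices, we get the required bound when $|x-y|<cR/4$. For all other $y$ it follows from $|h(x)-h(y)|\le M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for t-Embeddings}

\begin{proof}
Set $W=z+O$ and $W^*=z-O$. By \eqref{eq:const}, $J_a$ is the primitive of the t-holomorphic function $F(b)-a-\bar a\eta_b^2$. Its Jacobian is $|F(b)-a-\bar a\eta_b^2|^2$ on a black face $b$, and zero on white faces. For $a$ outside a finite union of lines, the Jacobian is positive on all the black faces under consideration. On a white face, $J_a$ takes values in a line and the triangulation has no interior vertex. So every component of a level set there reaches the boundary of the face, where it touches a black face. This proves (H3).

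To obtain (H1) and (H2), we change coordinates. Average $O$ over disks of radius $K\delta$. The increment of $O$ along a chord of length $\ell$ is at most $\kappa\ell+\delta$, so the average is $(\kappa+1/K)$-Lipschitz. Take $K=K(\kappa)$ large and interpolate on a fine grid. This gives a piecewise affine map $\widetilde O$ on $B(z_0,3R/4)$ that has Lipschitz constant $\kappa'=(1+\kappa)/2$ and satisfies $|\widetilde O-O|\le C\delta$.

The map $\Phi=z+\widetilde O$ is an orientation-preserving bi-Lipschitz homeomorphism onto its image. For $p\in B'$, this image contains the disk of radius $(1-\kappa')R/4$ about $\Phi(p)$. In the coordinate $\Phi$, (H1) holds with $C\delta$ in place of $\delta$. If $[\,\cdot\,]$ denotes the increment between two points, then
\[
\Re\Big(\overline{[z+\widetilde O]}\;[z-\widetilde O]\Big)=|[z]|^2-|[\widetilde O]|^2\ge(1-\kappa'^2)\,|[z]|^2 .
\]
Since $W^*$ is within $C\delta$ of $z-\widetilde O$, (H2) holds above a scale $C(\kappa)\delta$, with $\Lambda=\Lambda(\kappa)$.

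The map $W$ is $2$-Lipschitz in the original coordinate. Proposition \ref{prop:key} therefore shows that, on a disk $B(p,c'R)$ with $c'=c'(\kappa)$, the function $\Re I$ is $(CM/R)$-Lipschitz and $\osc\Im I\le CM$.

Now $iF$ is t-holomorphic for the choice $(i\eta_b,-i\eta_w)$, whose origami map is $-O$. Applying what we have just proved to $iI$ on $B(p,c'R)$ shows that $\Im I$ is $(CM/R)$-Lipschitz near $p$. Since $p$ was an arbitrary point of the convex set $B'$, the theorem follows.
\end{proof}

\begin{cor}\label{cor:C1}
Let $h_n$ be discrete harmonic in an open set $U$. Suppose the underlying graphs are orthodiagonal maps with mesh tending to $0$, or Tutte embeddings satisfying $\mathrm{LIP}(\Lambda,\delta_n)$ with $\delta_n\to0$. If $h_n\to f\in C^1(U)$ locally uniformly, then
\[
\frac{h_n(y)-h_n(x)}{|y-x|}-\Big\langle\nabla f(x),\frac{y-x}{|y-x|}\Big\rangle\longrightarrow0 ,
\]
uniformly over the edges $xy$ in any compact subset of $U$.
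\end{cor}

\begin{proof}
Let $\ell$ be the affine function tangent to $f$ at $x$. It is discrete harmonic. By Theorem \ref{thm:main} applied to $h_n-\ell$ on $B(x,r)$, the quantity above is at most $Cr^{-1}\osc_{B(x,r)}(h_n-\ell)$ in absolute value. Let $n\to\infty$ and then $r\to0$.
\end{proof}

\section{The Rate of Convergence of Gradients}\label{sec:rate}

In this section $G$ is an orthodiagonal map of mesh at most $\eps$, and all constants are absolute.

\subsection{Approximation by Continuous Harmonic Functions}

Cut each face $Q$ in two by an arc from $w_1$ to $w_2$. If the primal diagonal lies inside $Q$, use the broken line through its midpoint. Otherwise use the dual diagonal. The pieces containing a primal vertex $v$ form a cell $A_v$. For $g:V^\bullet\to\R$, let $\tilde g=g(v)$ on $A_v$. The following is the usual consistency estimate for finite volume schemes; compare \cite{EGH,BG}.

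\begin{lem}\label{lem:weak}
If $\varphi$ is smooth and supported at distance more than $4\eps$ from the complement of $\widehat G$, then
\[
\Big|\int\tilde g\,\Delta\varphi-\sum_v\varphi(v)\Delta^\bullet g(v)\Big|
\le C\eps\sum_Q\Area(Q)\,|\nabla_Qg|\sup_{\operatorname{conv}Q}|D^2\varphi| .
\]
\end{lem}

\begin{proof}
Let $\mathcal F_Q$ be the flux of $\nabla\varphi$ through the cutting arc of $Q$, from $A_{v_1}$ to $A_{v_2}$. By the divergence theorem and summation by parts, the expression to be estimated is
\[
-\sum_Q\big(g(v_2)-g(v_1)\big)\big(\mathcal F_Q-|e_Q^\circ|\,\nabla_Q\varphi\big).
\]
Replacing the cutting arc by the straight dual diagonal changes $\mathcal F_Q$ by the integral of $\Delta\varphi$ over a triangle of area at most $\eps|e_Q^\circ|$. The normal to that diagonal is $\tau_Q$. Hence the second factor is $O(\eps|e^\circ_Q|\sup|D^2\varphi|)$. To finish, use $|e_Q^\bullet||e_Q^\circ|=2\Area(Q)$.
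\end{proof}

Suppose that $B(0,1)\subset\widehat G$ and that $\eps$ is small. Fix a smooth cutoff $\chi$ that equals $1$ on $B(0,3/4)$ and is supported in $B(0,7/8)$. Let $N(z)=\frac1{2\pi}\log|z|$, and define
\[
\mathcal Pg(x)=\int\tilde g(y)\,\Delta_y\big[(1-\chi(y))N(y-x)\big]\,dy,\qquad x\in B(0,3/4).
\]
The integrand is supported where $\nabla\chi\neq0$. So $\mathcal Pg$ is harmonic, and its $C^3$ norm on $B(0,2/3)$ is at most $C\sup_{B(0,1)}|g|$. The same integral reproduces continuous harmonic functions. Hence, for affine $\ell$,
\begin{equation}\label{eq:Pl}
\|\mathcal P\ell-\ell\|_{C^1(B(0,2/3))}\le C\eps|\nabla\ell| .
\end{equation}

Let $k_\eps$ be a standard radial mollifier supported in $B(0,\eps)$. The test function $\varphi_x(y)=\chi(y)(N*k_\eps)(y-x)$ satisfies $\int\tilde g\,\Delta\varphi_x=(\tilde g*k_\eps-\mathcal Pg)(x)$. If $g$ is discrete harmonic in $B(0,1)$, apply Lemma \ref{lem:weak} to $\varphi_x$ and to its derivatives in $x$. For $x\in B(0,1/2)$ and $j=0,1$, this gives
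\begin{equation}\label{eq:P}
\big|\nabla^j(\tilde g*k_\eps-\mathcal Pg)(x)\big|\le C\eps\sum_{Q\subset B(0,0.9)}\frac{\Area(Q)\,|\nabla_Qg|}{(\dist(x,Q)+\eps)^{2+j}} .
\end{equation}
If $|g|\le1$, then $g$ is Lipschitz on $B(0,0.9)$ by Theorem \ref{thm:main}. Taking $j=0$, we get $|g-\mathcal Pg|\le C\eps\log(1/\eps)$ at the vertices of $B(0,1/2)$. We only need the following weaker form, obtained by rescaling.

\begin{lem}\label{lem:approx}
Let $r\ge C_0\eps$, and let $g$ be discrete harmonic in $B(x_0,r)\subset\widehat G$ with $|g|\le L$ there. There is a harmonic function $f$ on $B(x_0,r/2)$ with $|f|+r|\nabla f|\le CL$ and $|g-f|\le CL(\eps/r)^{1/2}$ at the primal vertices of this disk.
\end{lem}

\subsection{Proof of Theorem \ref{thm:rate}}

\begin{proof}
Normalize so that $z_0=0$, $R=1$ and $|h|\le1$. Fix $x_0\in B(0,1/2)$.

\medskip\noindent\textbf{Step 1: Approximation by one affine function at all scales.} We use an iteration in the manner of Avellaneda--Lin and Armstrong--Smart \cite{AL,AS}. Let $r_k=\theta^k/4$, where $\theta\in(0,1/4)$ will be chosen below. We construct harmonic polynomials $p_k$ of degree at most two, and numbers $d_k$, such that
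\[
|h-p_k|\le d_kr_k^2\qquad\text{at the primal vertices of }B(x_0,r_k).
\]
Start with $p_0=0$ and $d_0=16$. Let $\ell_k$ be the affine part of $p_k$ at $x_0$, and set $q_k=|D^2p_k|$ and $b_k=(\eps/r_k)^{1/2}(d_k+q_k)$.

Suppose that $r_k\ge C_0\eps$. The function $h-\ell_k$ is discrete harmonic and is bounded by $C(d_k+q_k)r_k^2$ on $B(x_0,r_k)$. Let $f_k$ be its approximation from Lemma \ref{lem:approx}. The harmonic function $f_k+\ell_k-p_k$ is bounded by $(d_k+Cb_k)r_k^2$ at the vertices of $B(x_0,r_k/2)$. Its gradient is at most $C(d_k+q_k)r_k$, and every point is within $2\eps$ of a primal vertex. So a bound of the same form holds throughout $B(x_0,r_k/3)$.

Obtain $p_{k+1}$ by adding to $p_k$ the second order Taylor polynomial of this function at $x_0$. Interior estimates for harmonic functions show that we can take
\[
d_{k+1}=C\theta(d_k+b_k)+C\theta^{-2}b_k,\qquad q_{k+1}\le q_k+C'(d_k+b_k).
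\]
Fix $\theta$ with $C\theta\le1/2$. Then $m_k=q_k+2C'd_k$ satisfies $m_{k+1}\le m_k(1+C''(\eps/r_k)^{1/2})$. These factors have a bounded product over the scales $r_k\ge C_0\eps$, so $d_k$ and $q_k$ stay bounded. Consequently, $\ell_{k+1}-\ell_k$ has value $O(r_k^2)$ and slope $O(r_k)$ at $x_0$.

Let $\ell$ be the last affine function constructed. Its slope is bounded, and $|h-\ell|\le Cr^2$ at the vertices of $B(x_0,r)$ for all $\eps\le r\le1/4$. Theorem \ref{thm:main} now gives
\begin{equation}\label{eq:C11}
\big|(h-\ell)(x)-(h-\ell)(y)\big|\le C\big(|x-x_0|+|y-x_0|+\eps\big)\,|x-y|
\end{equation}
for all primal vertices $x,y\in B(0,0.9)$.

\medskip\noindent\textbf{Step 2: Comparison with $f=\mathcal Ph$.} Apply \eqref{eq:P} to $g=h-\ell$ at $x_0$. Since $g=O(\eps^2)$ within distance $O(\eps)$ of $x_0$, the function $\tilde g*k_\eps$ has value $O(\eps^2)$ and gradient $O(\eps)$ at $x_0$. By \eqref{eq:C11}, the right side of \eqref{eq:P} is $O(\eps)$ for $j=0$ and $O(\eps\log(1/\eps))$ for $j=1$. Together with \eqref{eq:Pl}, this yields
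\[
|f(x_0)-\ell(x_0)|\le C\eps,\qquad|\nabla f(x_0)-\nabla\ell|\le C\eps\log(1/\eps).
\]
Taking $x_0$ to be a vertex gives the first estimate of the theorem.

Since $D^2f$ is bounded, these bounds and \eqref{eq:C11} show that $h-f$ has Lipschitz constant $C\eps\log(1/\eps)$ on the vertices of $B(x_0,10\eps)$. Two vertices with $|x-y|\ge\eps$ can be joined by a chain of $O(|x-y|/\eps)$ vertices, each within $2\eps$ of the segment $xy$, with steps of length at most $5\eps$. Summing along the chain gives the second estimate. Its optimality is Proposition \ref{prop:sharp}.
\end{proof}

\section{Rectangle Tilings and Spanning Trees}\label{sec:app}

\subsection{The Size of Each Tile}

Let $\Omega$ be a conformal rectangle, and let $G_n$ be orthodiagonal approximations as in the main theorem of \cite{BP}. The associated tiling assigns to a face $Q$ a rectangle of width $|h_n(v_2)-h_n(v_1)|$ and height $c_Q$ times that width. Here $h_n$ is the discrete harmonic real part of the tiling map. That theorem gives $h_n\to\Re\phi$ locally uniformly, where $\phi$ maps $\Omega$ conformally onto a rectangle. Corollary \ref{cor:C1} now describes the individual tiles. Below, $z_Q$ is any point of $Q$.

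\begin{cor}
Uniformly over the faces $Q$ in a compact subset of $\Omega$, the tile assigned to $Q$ satisfies
\[
\frac{\text{width}}{|e_Q^\bullet|}=\frac{\text{height}}{|e_Q^\circ|}=\big|\Re\big(\phi'(z_Q)\,\tau_Q\big)\big|+o(1).
\]
\end{cor}

\subsection{Edge Correlations of the Uniform Spanning Tree}

Let $\Omega$ be a bounded simply connected domain. Let $G_n$ be orthodiagonal maps with mesh tending to $0$, such that the domains $\widehat G_n\subset\Omega$ are simply connected and eventually contain any given compact subset of $\Omega$. Identify all primal boundary vertices of $G_n$. Let $\mathcal T_n$ be a spanning tree of the resulting primal network, chosen with probability proportional to the product of its conductances. Let $\mathcal G$ be the Dirichlet Green function of $-\Delta$ in $\Omega$.

\begin{thm}
Fix $k\ge2$. Let $Q_1,\dots,Q_k$ be faces of $G_n$ that stay in a compact subset of $\Omega$, at mutual distances bounded below. Write $z_j=z_{Q_j}$ and $\tau_j=\tau_{Q_j}$. The joint cumulant of the indicators of the events $\{e^\bullet_{Q_j}\in\mathcal T_n\}$ equals
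\[
\prod_{j=1}^k2\Area(Q_j)\cdot\bigg((-1)^{k-1}\sum_{\sigma}\prod_{j=1}^k\partial^{(1)}_{\tau_j}\partial^{(2)}_{\tau_{\sigma(j)}}\mathcal G(z_j,z_{\sigma(j)})+o(1)\bigg),
\]
uniformly in the choice of faces. The sum is over the $k$-cycles $\sigma$ of $\{1,\dots,k\}$, and the superscripts indicate the variable being differentiated.
\end{thm}

\begin{proof}
Let $g_n$ be the discrete Green function, so that $\Delta^\bullet g_n(\cdot,y)=-\mathbf 1_y$ with zero boundary values. The transfer current theorem \cite{BuPe} says that the edges of $\mathcal T_n$ form a determinantal process with kernel
\[
Y(Q,Q')=c_{Q'}\,|e^\bullet_Q|\,|e^\bullet_{Q'}|\;\nabla^{(1)}_Q\nabla^{(2)}_{Q'}g_n .
\]
The cumulant is therefore $(-1)^{k-1}\sum_\sigma\prod_jY(Q_j,Q_{\sigma(j)})$. In each product, the prefactors combine to $\prod_jc_{Q_j}|e^\bullet_{Q_j}|^2=\prod_j2\Area(Q_j)$. It remains to show that the mixed differences converge.

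By compactness, we may assume that $Q\to z$, $Q'\to z'\neq z$, $\tau_Q\to\tau$ and $\tau_{Q'}\to\tau'$. By Lemma \ref{lem:greenconv}, $g_n\to\mathcal G$ uniformly near $(z,z')$. Corollary \ref{cor:C1}, applied along arbitrary convergent sequences of poles $y$, gives
\[
\nabla_Q^{(1)}g_n(\cdot,y)\to\partial^{(1)}_\tau\mathcal G(z,y)\qquad\text{uniformly for $y$ near $z'$.}
\]
By the symmetry of $g_n$, the left side is discrete harmonic in $y$ near $z'$. A second application of Corollary \ref{cor:C1} gives $\nabla^{(1)}_Q\nabla^{(2)}_{Q'}g_n\to\partial^{(1)}_\tau\partial^{(2)}_{\tau'}\mathcal G(z,z')$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Elementary Estimates for the Green Function}

Convergence of Green functions on Tutte embeddings is proved in \cite{BCLR}. We give a short proof in the form used above, by a length--area argument like that of \cite{BP}.

\begin{lem}\label{lem:green}
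Let $\widehat G\subset\Omega$ be simply connected, with mesh at most $\eps$ and Green function $g$. Set $d=\dist(x,\partial\Omega)$ and $r=|x-y|$. If $d,r\ge C\eps$, then
\[
g(x,y)\le C\,\frac{\log(2\diam(\Omega)/d)}{\log^2(1+r/d)} .
\]
\end{lem}

\begin{proof}
Let $s=g(x,y)$, which we may assume is positive, and let $\psi=\min(g(\cdot,y),s)$. Summation by parts gives $\sum_Qc_Q(\psi(v_2)-\psi(v_1))^2\le s$.

For $0<t<s$, the maximum principle shows that $x$ and $y$ lie in the same component of $\{\psi>t\}$. The outer boundary of the union of the cells $A_v$ of this component surrounds $x$ and $y$, but no point of $\partial\Omega$. It therefore comes within $d$ of $x$ and has diameter at least $r$. It consists of cutting arcs of faces on whose primal diagonals $\psi$ crosses the level $t$. Summing over these faces,
\[
\sum\frac{|e_Q^\circ|}{\dist(x,Q)+d}\ge c\log(1+r/d).
\]
Integrate over $t$ and apply the Cauchy--Schwarz inequality:
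\[
cs\log(1+r/d)\le\sum_Q\frac{|\psi(v_2)-\psi(v_1)|\,|e_Q^\circ|}{\dist(x,Q)+d}
\le\sqrt s\,\bigg(\sum_Q\frac{2\Area(Q)}{(\dist(x,Q)+d)^2}\bigg)^{1/2}.
\]
The last sum is at most $C\log(2\diam(\Omega)/d)$.
\end{proof}

\begin{lem}\label{lem:greenconv}
In the setting of Section \ref{sec:app}.2, $g_n\to\mathcal G$ locally uniformly on $\Omega\times\Omega$ away from the diagonal.
\end{lem}

\begin{proof}
Let $y_n\to y\in\Omega$. By Lemma \ref{lem:green}, Theorem \ref{thm:main} and Lemma \ref{lem:approx}, every subsequence of $g_n(\cdot,y_n)$ has a further subsequence that converges locally uniformly on $\Omega\setminus\{y\}$. The limit $f$ is harmonic and nonnegative, and tends to zero at $\partial\Omega$ by Lemma \ref{lem:green}. Let $\varphi\in C_c^\infty(\Omega)$ equal $1$ near $y$. Lemma \ref{lem:weak} and Theorem \ref{thm:main} give $\int f\Delta\varphi=-1$. By B\^ocher's theorem and the maximum principle, $f=\mathcal G(\cdot,y)$.
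\end{proof}

\subsection{The Logarithm is Necessary}

\begin{prop}\label{prop:sharp}
There are $c>0$, orthodiagonal maps of mesh at most $\eps$, and uniformly bounded discrete harmonic functions $h_\eps$ on $B(0,1)$ with the following property. For every $K$ and all sufficiently small $\eps$, if $f$ is harmonic on $B(0,1/2)$ with $\osc f\le K$, then the Lipschitz constant of $h_\eps-f$ on the primal vertices of $B(0,1/2)$ is at least $c\,\eps\log(1/\eps)$.
\end{prop}

\begin{proof}
Take the triangular lattice of side $\eps$ as the primal graph. Its six lattice rays from the origin have angles $\theta_k=k\pi/3$. In the sector between rays $k$ and $k+1$, place the dual vertices at the centroids of the triangles, shifted by a vector $s_k$, where
\[
s_0=0,\qquad s_k-s_{k-1}=(-1)^k\beta\,\frac{\eps}{\sqrt3}\,ie^{i\theta_k}.
\]
These increments sum to zero around the origin. For a small fixed $\beta>0$ we obtain an orthodiagonal map. Its conductances are $(1+(-1)^k\beta)/\sqrt3$ along ray $k$, and $1/\sqrt3$ elsewhere.

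For $P(z)=\Re z^2$, a direct computation gives $\Delta^\bullet P(y)=\frac{2\beta}{\sqrt3}(-1)^k\eps^2\cos2\theta_k$ at the vertices $y\neq0$ of ray $k$, and $\Delta^\bullet P=0$ at all other vertices. Let $g_r$ be the Green function of a simply connected submap that is contained in $B(0,r)$ and contains $B(0,r-C\eps)$. Then
\[
h_\eps=P+\sum_yg_2(\cdot,y)\,\Delta^\bullet P(y)
\]
is discrete harmonic in $B(0,1)$.

By Lemma \ref{lem:green} and the maximum principle, $0\le g_{2r}(\cdot,y)-g_r(\cdot,y)\le C$ when $|y|\le r/2$ and $r\ge C\eps$. The same holds for disks centered at $y$. Summing over dyadic radii gives $g_2(x,y)\le C\log(8/(|x-y|+\eps))$, and hence $|h_\eps-P|\le C\eps$.

Let $Q$ be the face whose primal diagonal goes from $0$ to $\eps$, and let $y$ lie on ray $k$. By Theorem \ref{thm:main}, the gradient of $g_{2r}(\cdot,y)-g_r(\cdot,y)$ on $Q$ is $O(1/r)$. So for large $L$ and a dyadic radius $r_0\in[L|y|,2L|y|)$ with $r_0\le1$, replacing $g_2$ by $g_{r_0}$ changes this gradient by $O(1/(L|y|))$. After rescaling, Lemma \ref{lem:greenconv} and Corollary \ref{cor:C1} apply to $g_{r_0}$. Letting $L\to\infty$, we obtain
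\[
\nabla_Qg_2(\cdot,y)=\frac{\cos\theta_k+o(1)}{2\pi|y|}\qquad\text{as }|y|\to0\text{ and }\eps/|y|\to0 .
\]
When $|y|=O(\eps)$, this gradient is $O(1/\eps)$, because a unit current carries at most $1$ through any edge. When $|y|$ is bounded below, it is $O(1)$ by Theorem \ref{thm:main}. These two ranges contribute $O(\eps)$ to $\nabla_Q(h_\eps-P)$. Since $\sum_k(-1)^k\cos2\theta_k\cos\theta_k=3$, we conclude that
\[
\nabla_Q(h_\eps-P)=\Big(\frac{\sqrt3\,\beta}{\pi}+o(1)\Big)\,\eps\log(1/\eps).
\]

Let $\lambda$ be the Lipschitz constant in the statement. The oscillation of $f-P$ on the vertices of $B(0,1/2)$ is $O(\lambda+\eps)$. Its gradient on $B(0,1/3)$ is $O(K+1)$, so its oscillation on all of $B(0,1/4)$ is $O(\lambda+(K+1)\eps)$. As $f-P$ is harmonic, $\nabla_Q(f-P)$ obeys the same bound. Therefore $|\nabla_Q(h_\eps-P)|\le C(\lambda+(K+1)\eps)$, which proves the proposition.
\end{proof}

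\end{document}
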